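\documentclass[12pt]{article}
\usepackage{mathpazo,amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cop}{\operatorname{cop}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calV}{\mathcal{V}}

\begin{document}
\title{Planted Subgraph Detection at Every Density:\\ A Converse to the Low-Degree Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the detection of an arbitrary graph $\Gamma$, whose edges are present with probability $p$, in an Erd\H{o}s-R\'enyi graph of density $q<p$. Low-degree polynomials are the usual source of evidence that such a problem is hard. We prove that the method also works in the opposite direction. For every planted structure, all densities and every degree $\s D$, the value of one convex program decides between two outcomes. Either the degree-$\s D$ likelihood ratio is bounded after conditioning on the planted edges, or an explicit test with running time $n^{O(\s D)}$ succeeds once the $\chi^2$-divergence per edge is multiplied by four. With unrestricted degree, this locates the statistical threshold within a factor of four. For $\s D=n^{o(1)}$ we obtain a combinatorial criterion on $\Gamma$, and a single test, depending on neither $\Gamma$ nor $p$, that attains it. As an application we find the low-degree threshold for a planted bipartite graph in the regime $\chi^2(p\|q)\gg1$, which was left open by Rotenberg, Huleihel and Shayevitz. When the two sides are unbalanced, the threshold is a staircase and not the log-density line. The converse also holds for Gaussian additive models with an arbitrary prior.
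\end{abstract}

\section{Introduction}

Suppose that a copy of a known graph $\Gamma$ may have been hidden in an Erd\H{o}s-R\'enyi graph $\calG(n,q)$, with each edge of the copy present with probability $p>q$. We would like to know when it can be detected, and at what computational cost. Taking $\Gamma$ to be a clique gives the planted clique and planted dense subgraph problems. Rotenberg, Huleihel and Shayevitz \cite{RHS} treated complete bipartite graphs, with matching bounds when $p=O(q)$. They raised the question of what governs the thresholds for a general $\Gamma$. They also left open, even for bipartite graphs, the regime in which the divergence $\chi^2(p\|q)=\frac{(p-q)^2}{q(1-q)}$ grows polynomially.

Computational thresholds for such problems are usually predicted by the low-degree method \cite{HS17,Hop18,KWB}. One projects the likelihood ratio onto the polynomials of degree at most $\s D$, and a bounded norm is taken as evidence against algorithms with running time roughly $n^{\s D}$. The method is one-sided. A diverging norm may be caused by a rare event, and does not by itself give an algorithm. One must then either find an event to condition on, or design a test for the problem at hand.

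Yu, Zadik and Zhang \cite{YZZ} drew attention to this lack of positive results. They proved that counting stars is optimal for every $\Gamma$ when $\s D=O(1)$, $p=1$ and $q=\Omega(1)$, and that it stops being optimal if $\s D$ grows or $q$ vanishes. Elimelech and Huleihel \cite{EH} settled the case of fixed $p$ and $q$ at logarithmic degree. For sparse graphs with $p\gg q$, a regime that contains the average-case densest $k$-subgraph problem \cite{BCCFV}, thresholds were known only for particular families of graphs.

\paragraph{Main contributions.}
We make no assumption on $\Gamma$, $p$, $q$ or $\s D$. Let $\tau=(1-q)/q$. We define a number $\kappa_{\s D}(\tau)\in(0,1]$ as the value of a convex program, and show that it determines the phases as in Table~\ref{tab}.

\begin{table}[t]
\centering
\begin{tabular}{|c||c|c|}
\hline
 & Meaning & Condition\\
\hline
$\s{Impossible}$ & no test achieves strong detection & $\kappa_{\infty}(\tau)=\Omega(1)$\\
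\hline
$\s{Hard}$ & no degree-$\s D$ polynomial strongly separates & $\kappa_{\s D}(\tau)=\Omega(1)$\\
\hline
$\s{Easy}$ & strong detection in time $n^{O(\s D)}$ & $\kappa_{\s D}(\tau/4)=o(1)$\\
\hline
\end{tabular}
\caption{Detection thresholds for an arbitrary planted structure.}
\label{tab}
\end{table}

\begin{itemize}
\item \emph{A converse to the low-degree method} (Theorems~\ref{thm:lower} and~\ref{thm:upper}). The quantity $\kappa_{\s D}(\tau)$ is bounded away from zero exactly when some conditioning of constant probability on the planted edges bounds the low-degree likelihood ratio. If it tends to zero, an explicit test succeeds at $4\tau$. The factor four does not depend on $\s D$, so the result covers polynomial-time, subexponential-time and unrestricted tests together.
\item \emph{The threshold of an arbitrary graph} (Theorem~\ref{thm:graph}). Up to factors polynomial in $\s D$, detection at degree $\s D$ is governed by a combinatorial condition on the connected subgraphs of $\Gamma$ with at most $\s D$ edges. One test attains this threshold for all $\Gamma$ and $p$.
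\item \emph{Bipartite graphs} (Theorem~\ref{thm:bip}). For sides of polynomial size and $q=n^{-\gamma}$ with $0<\gamma<1$, we give the threshold in closed form.
\item \emph{Gaussian models} (Theorem~\ref{thm:gauss}). The same converse holds for any signal in white Gaussian noise.
\end{itemize}

The idea is as follows. If no conditioning works, convex duality supplies a polynomial $f$ that is small under the null, and whose mean given the planted edges is usually large. This is not yet a test, because under the alternative the fluctuations of $f$ can be far larger than its mean. We therefore resample half of the observed graph and average $f^2$ over the resampling. Reverse hypercontractivity shows that this average is rarely much smaller than the squared mean, whatever the degree of $f$ and the density $q$.

\paragraph{Related Work.}
Conditioning is a standard part of second moment arguments \cite{ACV}. It was adapted to low-degree polynomials in \cite{BEH,CGH}. Dhawan, Mao and Wein \cite{DMW} used it to establish the log-density threshold of \cite{BCCFV} for planted dense subgraphs and subhypergraphs, and showed that the unconditioned norm is misleading there. A bipartite log-density framework for a different objective appears in \cite{CDM}. Polynomial upper bounds have been constructed for specific problems, such as planted clique \cite{LDUB}, and the subexponential algorithms for spiked tensors \cite{WEM} rest on spectral estimates designed for that model.

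Other recent work asks what a bounded low-degree norm implies \cite{HKK,CL}. It does not imply hardness for all algorithms in complete generality \cite{BHJK,Mao}. In this paper ``hard'' always refers to the stated class of polynomial statistics, and no conjecture is assumed.

Our convex program is a quadratic relative of Talagrand's fractional expectation threshold \cite{Tal,FKNP}. The notion of spread comes from that literature, and was used for the recovery of planted subgraphs in \cite{MNSSZ}. Reweighting a distribution by convex duality is the idea behind hard-core lemmas \cite{Imp}; see \cite{NR} for planted clique. Reverse hypercontractivity is due to Borell \cite{Bor}, and its extension to arbitrary product spaces is due to Mossel, Oleszkiewicz and Sen \cite{MOS}.

\paragraph{Notation.}
Let $\calE$ be the edge set of the complete graph $\s K_n$. We identify a graph with its edge set and ignore isolated vertices. Thus $|H|$ is the number of edges of $H$, and $v(H)$ is the number of vertices they cover. The number of subgraphs of $A$ isomorphic to $H$ is $\cop(H,A)$. We write $x_+=\max\{x,0\}$. The subscripts $0$ and $1$ on $\pr$, $\E$ and $\Var$ refer to the null and the alternative, and $\|\cdot\|$ is the $L^2$ norm under the null.

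\section{Problem Formulation}

\begin{problem}[Planted set]\label{prob:set}
Let $A$ be a random subset of $\calE$ with an arbitrary law, and let $W\sim\calG(n,q)$ be independent of $A$, where $0<q<1$. Given $\s G$, decide between
\[
\calH_0:\ \s G=W\qquad\text{and}\qquad \calH_1:\ \s G=A\cup W .
\]
\end{problem}

\begin{problem}[Planted subgraph]\label{prob:graph}
Let $\Gamma$ be a graph on at most $n$ vertices, and let $q<p\le1$. This is the case of Problem~\ref{prob:set} in which $A$ is obtained from a uniformly random copy of $\Gamma$ in $\s K_n$ by keeping each edge independently with probability $s=\frac{p-q}{1-q}$.
\end{problem}

In Problem~\ref{prob:graph}, each edge of the copy appears in $\s G$ with probability $p$. Throughout, we put
\[
\tau\triangleq\frac{1-q}{q},\qquad \lambda\triangleq\chi^2(p\|q)=s^2\tau .
\]
The risk of a test $\phi$ is $\s R(\phi)=\pr_0(\phi=1)+\pr_1(\phi=0)$, and $\s R^\star$ is its minimum. A sequence of tests achieves \emph{strong detection} if its risk tends to zero. A polynomial $h$ \emph{strongly separates} the hypotheses if $\Var_0h+\Var_1h=o((\E_1h-\E_0h)^2)$.

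The functions $\psi_T(\s G)=\prod_{e\in T}(\s G_e-q)/\sqrt{q(1-q)}$, for $T\subseteq\calE$, are an orthonormal basis under $\calH_0$. Those with $|T|\le\s D$ span the polynomials of degree at most $\s D$. They satisfy
\begin{equation}\label{eq:psi}
\E_1[\psi_T\mid A]=\tau^{|T|/2}\,\Ind\{T\subseteq A\}.
\end{equation}
We write $\s L^{\le\s D}$ for the projection of the likelihood ratio onto these polynomials. A \emph{latent event} is an event $\calG$ of positive probability determined by $A$ and by independent coin flips. Conditioning $\calH_1$ on $\calG$ gives the projection $\s L_{\calG}^{\le\s D}$.

\begin{definition}\label{def:kappa}
A \emph{weighting of degree $\s D$} assigns a number $w_T\ge0$ to each $T\subseteq\calE$ with $1\le|T|\le\s D$. Put $w(A)=\sum_{T\subseteq A}w_T$, and define
\begin{equation}\label{eq:kappa}
J_\tau(w)\triangleq\sum_Tw_T^2\,\tau^{-|T|}+\E\big(1-w(A)\big)_+^2,\qquad
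\kappa_{\s D}(\tau)\triangleq\min_wJ_\tau(w).
\end{equation}
We write $\kappa_\infty$ for the case $\s D=|\calE|$.
\end{definition}

So $\kappa_{\s D}(\tau)$ is small when the planted set can be fractionally covered by small sets at low quadratic cost. It depends only on $\tau$ and the law of $A$, and is nonincreasing in both $\tau$ and $\s D$.

\section{Main Results}

We state the lower bounds first, then the matching test. We then make the threshold explicit for a general graph and for a bipartite graph.

\paragraph{Lower bounds.}

\begin{theorem}[Lower bounds]\label{thm:lower}
Consider Problem~\ref{prob:set}, let $\s D\ge1$, and put $\kappa=\kappa_{\s D}(\tau)$.
\begin{enumerate}
\item There is a latent event $\calG$ with $\pr(\calG)=\kappa$ and $\|\s L_{\calG}^{\le\s D}\|^2\le1/\kappa$. Conversely, every latent event satisfies $\pr(\calG)/\|\s L_{\calG}^{\le\s D}\|^2\le\kappa$.
\item Every polynomial $h$ of degree at most $\s D$ satisfies
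\begin{equation}\label{eq:sep}
(\E_1h-\E_0h)^2\le\frac{1-\kappa}{\kappa}\,(\Var_0h+\Var_1h).
\end{equation}
\item The optimal risk satisfies $\s R^\star\ge\kappa_\infty(\tau)/2$.
\end{enumerate}
\end{theorem}

\paragraph{Upper bounds.}
For $\rho\in[0,1]$, let $\s G'$ be obtained from $\s G$ by keeping each coordinate with probability $\rho$ and otherwise redrawing it from $\s{Bern}(q)$, independently over the coordinates. Write $\s T_\rho h(\s G)=\E[h(\s G')\mid\s G]$.

\begin{theorem}[Algorithmic upper bound]\label{thm:upper}
Consider Problem~\ref{prob:set}. Let $w$ be a weighting of degree $\s D$ with $J_{\tau/4}(w)\le\varepsilon$, and define
\[
f=\sum_Tw_T\,(\tau/4)^{-|T|/2}\,\psi_T,\qquad F=\s T_{1/2}(f^2),\qquad \phi=\Ind\{F(\s G)>\sqrt\varepsilon/2\}.
\]
Then $\s R(\phi)\le4\sqrt\varepsilon$. In particular, there is a test of this form with risk at most $4\sqrt{\kappa_{\s D}(\tau/4)}$.
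\end{theorem}

The statistic $F$ is an average of squares of polynomials of degree at most $\s D$. Each $\s T_{1/2}(\psi_T\psi_{T'})$ is a product of at most $2\s D$ univariate factors, so $F$ is evaluated in $n^{O(\s D)}$ arithmetic operations once $w$ is known. The weights depend only on the model. Since they are nonnegative, the same test keeps its guarantee if $A$ is enlarged in any way that is independent of $W$.

Theorems~\ref{thm:lower} and~\ref{thm:upper} give Table~\ref{tab}. With unrestricted degree they read
\[
\tfrac12\,\kappa_\infty(\tau)\le\s R^\star\le4\sqrt{\kappa_\infty(\tau/4)}.
\]
In two important cases no conditioning is needed. For Problem~\ref{prob:graph} define
\[
Z_{\s D}(x)\triangleq\sum_{H:\,|H|\le\s D}x^{|H|}\,\frac{\cop(H,\Gamma)^2}{\cop(H,\s K_n)},
\]
where $H$ runs over the isomorphism types of subgraphs of $\s K_n$, and the empty graph contributes $1$. Then $\|\s L^{\le\s D}\|^2=Z_{\s D}(\lambda)$.

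\begin{corollary}\label{cor:plain}
Consider Problem~\ref{prob:graph}. Put $\rho=1/2$ if $p=1$, and $\rho=q/(p+q)$ otherwise. For every $\s D$ there is a test, computable from $\Gamma$ and $\s G$ in $n^{O(\s D)}$ operations, with risk at most $4/\sqrt{Z_{\s D}(\rho^2\lambda)}$.
\end{corollary}

Hence, if $p=1$ or $p=O(q)$, divergence of the ordinary low-degree norm yields an algorithm, at the price of a constant factor in $\lambda$. This holds for every $\Gamma$ and every growth rate of $\s D$.

\paragraph{Computational limits for an arbitrary graph.}
The next definition involves only the subgraphs of $\Gamma$.

\begin{definition}\label{def:rich}
The graph $\Gamma$ is \emph{$(\s D,u,x)$-rich} if there is a probability distribution $\pi$ on the connected subgraphs $T\subseteq\Gamma$ with $1\le|T|\le\s D$ such that
\begin{equation}\label{eq:rich}
\pi(T)\le x^{|T|/2}\,n^{-v(T)/2}\ \text{ for all }T,\qquad
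\pi(\{T:T\supseteq U\})\le u^{|U|}\ \text{ for all }U\subseteq\Gamma .
\end{equation}
\end{definition}

With $x=\lambda$, the first condition says that $\Gamma$ has enough small subgraphs to stand out from the fluctuations of the null. With $u=s$, the second says that they are spread widely enough for many of them to survive in $A$.

\begin{theorem}[Threshold for an arbitrary graph]\label{thm:graph}
Consider Problem~\ref{prob:graph}, and let $\s D\ge1$ and $M\ge16$.
\begin{enumerate}
\item Suppose that $\Gamma$ is $\big(\s D,\frac{s}{\s DM},\frac{\lambda}{48\s DM}\big)$-rich. If $p=1$, the second parameter may be replaced by $1$. Put $t=\tau/(12\s DM)$, and let $w_T=t^{|T|/2}n^{-v(T)/2}$ for connected $T$ with $1\le |T|\le\s D$, and $w_T=0$ otherwise. Then the test of Theorem~\ref{thm:upper} with $\varepsilon=10/M$ has risk at most $13/\sqrt M$.
\item Suppose that $\Gamma$ is not $(\s D,Ms,24\s D^5M^3\lambda)$-rich. Then $\kappa_{\s D}(\tau)\ge1-5/M$. Moreover, if $F$ is any sum of squares of polynomials of degree at most $\s D/2$, then for all $r>0$,
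\begin{equation}\label{eq:sos}
\pr_1\big(F>r\,\E_0F\big)\le\frac4M+\frac8r .
\end{equation}
\end{enumerate}
\end{theorem}

If $\s D=n^{o(1)}$ and $M\to\infty$ slowly, the two hypotheses are complementary up to factors $n^{o(1)}$ in $s$ and $\lambda$. The test in the first part depends only on $n$, $q$, $\s D$ and $M$. It rejects only when a sum of squares exceeds $\sqrt M$ times its null mean, so it belongs to the class of tests that \eqref{eq:sos} rules out. At this scale the upper and lower bounds therefore concern the same class, up to a factor of two in the degree.

\paragraph{Phase diagrams.}
Let $\Gamma$ be the complete $k_{\s R}\times k_{\s L}$ bipartite graph, and suppose that
\[
k_{\s R}=n^{a+o(1)},\qquad k_{\s L}=n^{b+o(1)},\qquad q=n^{-\gamma+o(1)},\qquad p-q=n^{-\beta+o(1)},
\]
with constants $0<b\le a<1$, $0<\gamma<1$ and $\beta>0$. Put $\ell=\gamma-2\beta$, so that $\lambda=n^{\ell+o(1)}$. Put $j=\max\{1,\lfloor a/\beta\rfloor\}$, and define
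\begin{equation}\label{eq:Theta}
\Xi\triangleq\max\big\{\,2a+2b-2+\ell,\ \ 2a-1+\ell,\ \ 2a-1+j\ell,\ \ (j+1)(b\gamma-\beta)+a-b\,\big\}.
\end{equation}

\begin{theorem}[Bipartite graphs]\label{thm:bip}
If $\Xi>0$, then the test of Theorem~\ref{thm:graph}, with a constant $\s D$ and $M=\log n$, achieves strong detection in polynomial time. If $\Xi<0$, then there is $\eta>0$ such that the conclusions of Theorem~\ref{thm:graph}(2) hold with $\s D=\lfloor n^\eta\rfloor$ and $M=n^\eta$ for all large $n$. In particular $\kappa_{\s D}(\tau)\to1$.
\end{theorem}

The first two terms in \eqref{eq:Theta} are the thresholds of the count and degree tests of \cite{RHS}. The other two matter in the regime left open there, where $a<1/2$ and $\gamma>2\beta$. For $a<1/2$, the condition $\Xi>0$ becomes
\[
\gamma>\min\Big\{2\beta+\frac{1-2a}{j},\ \ \frac\beta b-\frac{a-b}{(j+1)b}\Big\}.
\]
Suppose $\beta\le a$. If $a=b$, this is the log-density threshold $\gamma>\beta/a$ of \cite{BCCFV,DMW}. If $a>b$, the boundary meets the line $\gamma=\beta/a$ exactly when $a/\beta$ is an integer, and lies strictly above it otherwise; see Figure~\ref{fig}.

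\begin{figure}[t]
\centering
\begin{tikzpicture}[x=30cm,y=4.6cm]
\tikzstyle{every node}=[font=\footnotesize]
\filldraw[fill=red!25] (0,0) rectangle (0.3,1);
\filldraw[fill=blue!25] (0,0)--(0.041667,0.166667)--(0.04375,0.1875)--(0.05,0.2)--(0.053125,0.23125)--(0.0625,0.25)--(0.067708,0.302083)--(0.083333,0.333333)--(0.09375,0.4375)--(0.125,0.5)--(0.15625,0.8125)--(0.25,1)--(0,1)--cycle;
\draw[dashed] (0,0)--(0.25,1);
\draw[->] (0,0)--(0.315,0) node[right] {$\beta$};
\draw[->] (0,0)--(0,1.08) node[above] {$\gamma$};
\node[below] at (0.083333,0) {$a/3$};
\node[below] at (0.125,0) {$a/2$};
\node[below] at (0.25,0) {$a$};
\node[left] at (0,0) {$0$};
\node[left] at (0,0.5) {$1/2$};
\node[left] at (0,1) {$1$};
\node at (0.06,0.72) {$\s{Easy}$};
\node at (0.21,0.3) {$\s{Hard\ or\ impossible}$};
\end{tikzpicture}
\caption{Phase diagram for $a=1/4$ and $b=1/10$. The dashed line is $\gamma=\beta/a$. Steps with $j\ge6$ are not drawn.}
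\label{fig}
\end{figure}

\paragraph{Gaussian models.}
Let $Z$ be a standard Gaussian vector in $\mathbb R^N$, and let $X$ be an independent random vector with finite moments. We test $Y=Z$ against $Y=X+Z$. Define
\[
\kappa_{\s D}[X]\triangleq\min_f\Big\{\E f(Z)^2+\E\big(1-\E[f(X+Z)\mid X]\big)_+^2\Big\},
\]
where $f$ runs over the polynomials of degree at most $\s D$ with $\E f(Z)=0$.

\begin{theorem}[Gaussian additive models]\label{thm:gauss}
Inequality \eqref{eq:sep} holds with $\kappa=\kappa_{\s D}[X]$. Thresholding a polynomial of degree at most $2\s D$ gives a test with risk at most $4\sqrt{\kappa_{\s D}[X/2]}$. If $X$ is uniform on an orbit of a compact group of orthogonal matrices, this risk is at most $4/\|\s L^{\le\s D}_{X/2}\|$, where $\s L_{X/2}$ is the likelihood ratio for the signal $X/2$.
\end{theorem}

The orbit condition holds for spiked matrices and tensors with a spherical or Rademacher prior, or a Rademacher prior of fixed sparsity. For these models, a proof that the low-degree norm diverges, such as the one for spiked tensors in \cite{KWB}, immediately gives an algorithm with running time $N^{O(\s D)}$.

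\section{Proofs}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Let $\calV$ be the space of polynomials of degree at most $\s D$ with null mean zero. For $f\in\calV$ put $\bar f=\E_1[f\mid A]$ and
\[
J(f)=\|f\|^2+\E(1-\bar f)_+^2 .
\]
Write $f=\sum_Tw_T\tau^{-|T|/2}\psi_T$ with real $w_T$. By \eqref{eq:psi}, $J(f)$ is the expression $J_\tau(w)$ in \eqref{eq:kappa}.

The function $J$ is convex, continuously differentiable and coercive. Let $f^\star$ minimize it, and put $g=(1-\bar f^\star)_+$. Stationarity gives
\begin{equation}\label{eq:kkt}
\E_0[f^\star h]=\E[g\,\bar h]=\E_1[g\,h(\s G)]\qquad\text{for all }h\in\calV .
\end{equation}
Taking $h=\psi_T$ shows that the weights of $f^\star$ are nonnegative. Therefore $J(f^\star)=\kappa$ and $0\le g\le1$.

Taking $h=f^\star$ gives $\|f^\star\|^2=\E[g(1-g)]$, because $\bar f^\star=1-g$ wherever $g>0$. Since $\kappa=\|f^\star\|^2+\E g^2$, we obtain
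\begin{equation}\label{eq:id}
\E g=\kappa,\qquad \|f^\star\|^2+\Var g=\kappa(1-\kappa).
\end{equation}
Also $\kappa>0$, since $\kappa=0$ would force both $f^\star=0$ and $g=0$, whereas $f^\star=0$ gives $g=1$.

\emph{Part 1.} Let $\calG$ occur with probability $g$ given $A$. Then $\pr(\calG)=\kappa$, and \eqref{eq:kkt} says that $\s L_{\calG}^{\le\s D}=1+f^\star/\kappa$. By \eqref{eq:id}, its squared norm is at most $1+(1-\kappa)/\kappa=1/\kappa$.

Conversely, let $\calG$ be a latent event with $\|\s L_{\calG}^{\le\s D}\|^2=1+\delta$. Every $f\in\calV$ satisfies $\E[\bar f\mid\calG]\le\sqrt\delta\,\|f\|$. By Jensen's inequality,
\[
J(f)\ge\pr(\calG)\Big(\|f\|^2+\big(1-\sqrt\delta\,\|f\|\big)_+^2\Big)\ge\frac{\pr(\calG)}{1+\delta}.
\]

\emph{Part 2.} We may assume that $h\in\calV$. By \eqref{eq:kkt},
\[
\kappa\,\E_1h=\E_0[f^\star h]-\operatorname{Cov}_1(g,h).
\]
The Cauchy--Schwarz inequality and \eqref{eq:id} bound the square of the right-hand side by $\kappa(1-\kappa)(\Var_0h+\Var_1h)$. This is \eqref{eq:sep}.

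\emph{Part 3.} Apply \eqref{eq:sep} with $\s D=|\calE|$ to an optimal deterministic test. Each variance is at most the corresponding error probability, so $(1-\s R^\star)^2\le\s R^\star(1-\kappa)/\kappa$. If $\s R^\star<\kappa/2$, the left-hand side exceeds $1-\kappa$ and the right-hand side does not. \qed

\subsection{Proof of Theorem~\ref{thm:upper} and Corollary~\ref{cor:plain}}

The first lemma is a form of reverse hypercontractivity in the spirit of \cite{Bor,MOS}. We include a proof that gives the constant we use.

\begin{lemma}\label{lem:rh}
Let $(Y_e,Y'_e)_e$ be finitely many independent pairs of random variables, each taking finitely many values. Suppose that for every $e$ and every possible value $y$ of $Y_e$, the law of $Y'_e$ given $Y_e=y$ is at least one half of the law of $Y'_e$, as a measure. Then every real function $f$ satisfies
\begin{equation}\label{eq:rh}
\E\left[\frac1{\E[f(Y')^2\mid Y]}\right]\le\frac1{(\E|f(Y')|)^2}.
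\end{equation}
\end{lemma}

\begin{proof}
Replacing $f$ by $|f|+\epsilon$ and letting $\epsilon\downarrow0$, we may assume that $f>0$.

Consider first a single pair, and let $\nu$ be the law of $Y'$. Normalize so that $\E_\nu f=1$, and put $m=\E_\nu f^2\ge1$ and $u=(f^2+m)/2$. The conditional law of $Y'$ can be written as $\frac12\nu+\frac12K(Y,\cdot)$, where $K$ is a Markov kernel with $\E K(Y,\cdot)=\nu$. Hence $\E[f(Y')^2\mid Y]=\int u\,\mathrm dK(Y,\cdot)$. By Jensen's inequality, the left-hand side of \eqref{eq:rh} is at most $\E_\nu[1/u]$. Now
\[
\frac1u=\frac1m-\frac{u-m}{m^2}+\frac{(u-m)^2}{m^2u},\qquad
\frac{(u-m)^2}{u}=\frac{(f-\sqrt m)^2(f+\sqrt m)^2}{2(f^2+m)}\le(f-\sqrt m)^2 .
\]
We have $\E_\nu u=m$ and $\E_\nu(f-\sqrt m)^2=2m-2\sqrt m$. With $y=m^{-1/2}$ this gives
\[
\E_\nu[1/u]\le3y^2-2y^3=1-(1-y)^2(1+2y)\le1 .
\]

For several pairs we use induction. Write $Y=(Y_1,Y_*)$ and fix $Y_*$. Put
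\[
G(y')=\E[f(y',Y'_*)^2\mid Y_*]^{1/2},\qquad f_*(\cdot)=\E f(Y'_1,\cdot).
\]
By the case of one pair, the average over $Y_1$ of $1/\E[f(Y')^2\mid Y]$ is at most $(\E_{Y_1'} G(Y'_1))^{-2}$. By Minkowski's inequality, $(\E_{Y_1'} G(Y_1'))^2\ge\E[f_*(Y'_*)^2\mid Y_*]$. Average over $Y_*$ and apply the induction hypothesis to $f_*$.
\end{proof}

The second lemma turns a large conditional mean into a test.

\begin{lemma}\label{lem:test}
Let $Y'$ be produced from the observation $Y$ by a Markov kernel that preserves the null law. For a function $f$, put $F(Y)=\E[f(Y')^2\mid Y]$. Let $X$ be a latent variable under the alternative, and put $m(X)=\E_1[f(Y')\mid X]$. Suppose that \eqref{eq:rh} holds under the alternative conditionally on $X$, and that
\[
\|f\|^2+\E(1-m(X))_+^2\le\varepsilon .
\]
Then the test $\Ind\{F>\sqrt\varepsilon/2\}$ has risk at most $4\sqrt\varepsilon$.
\end{lemma}

\begin{proof}
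We may assume that $\varepsilon\le1/4$. Put $\theta=\sqrt\varepsilon/2$. Since $\E_0F=\|f\|^2$, Markov's inequality gives $\pr_0(F>\theta)\le\|f\|^2/\theta$. Applied to $1/F$ together with \eqref{eq:rh}, it gives $\pr_1(F\le\theta\mid X)\le\theta/m(X)^2$. Therefore
\[
\pr_1(F\le\theta)\le\pr(m(X)<1/2)+4\theta\le4\,\E(1-m(X))_+^2+4\theta .
\]
As $4\le1/\theta$, the risk is at most $\varepsilon/\theta+4\theta=4\sqrt\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Take $X=A$, $Y=\s G$ and $Y'=\s G'$ with $\rho=1/2$. Given $A$, the pairs $(\s G_e,\s G'_e)$ are independent. If $e\notin A$, then $\s G'_e\sim\s{Bern}(q)$, and its law given $\s G_e$ is at least $\frac12\s{Bern}(q)$. If $e\in A$, then $\s G_e$ is constant, and the hypothesis of Lemma~\ref{lem:rh} holds trivially. So \eqref{eq:rh} holds given $A$.

Since $\s T_{1/2}\psi_T=2^{-|T|}\psi_T$, equation \eqref{eq:psi} gives $m(A)=w(A)$. Also $\|f\|^2=\sum_Tw_T^2(\tau/4)^{-|T|}$. Lemma~\ref{lem:test} completes the proof.
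\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plain}]
Let $X$ be the random copy of $\Gamma$, before any edges are deleted, and use $\s T_\rho$. Given $X$, the hypothesis of Lemma~\ref{lem:rh} holds for $e\notin X$ because $\rho\le1/2$. For $e\in X$ it is trivial if $p=1$. Otherwise the law of $\s G'_e$ given $\s G_e$ is at least $(1-\rho)\s{Bern}(q)$. For $\rho=q/(p+q)$ this is at least $\frac12\s{Bern}(q+\rho(p-q))$, as required.

Put $x=\rho^2\lambda$, $Z=Z_{\s D}(x)$ and $\mu(T)=\pr(T\subseteq X)$. If $T$ is a copy of $H$, then $\mu(T)=\cop(H,\Gamma)/\cop(H,\s K_n)$. Take
\[
f=\frac1Z\sum_{1\le|T|\le\s D}x^{|T|/2}\mu(T)\,\psi_T .
\]
Then $\|f\|^2=(Z-1)/Z^2$. Since $\E_1[\psi_T(\s G')\mid X]=x^{|T|/2}\Ind\{T\subseteq X\}$, we have $m(X)=(Z-1)/Z$ for every copy $X$. Lemma~\ref{lem:test} applies with $\varepsilon=1/Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:graph}}

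For a graph $A$ and $t>0$, define
\[
\Phi(A;t)=\sum_{\substack{T\subseteq A\text{ connected}\\1\le|T|\le\s D}}t^{|T|/2}\,n^{-v(T)/2}.
\]
This depends only on the isomorphism type of $A$. When we study its distribution, we may therefore regard $A$ as a random subgraph of $\Gamma$.

\subsubsection{Upper bound}

The weighting in the theorem has $w(A)=\Phi(A;t)$. A connected graph with $z$ edges has at most $z+1$ vertices. So for $z\le\s D$,
\[
\sum_{T\subseteq\calE\text{ connected},\ |T|=z}n^{-v(T)}\le\sum_{v=2}^{z+1}\frac1{v!}\binom{z(z+1)/2}{z}\le(3\s D)^z .
\]
Hence
\[
\sum_Tw_T^2(\tau/4)^{-|T|}\le\sum_{z\ge1}(12\s Dt/\tau)^z=\frac1{M-1}.
\]

Let $\pi$ witness richness, and put $S=\sum_{T\subseteq A}\pi(T)s^{-|T|}$. Then $\E S=1$. By the second condition in \eqref{eq:rich},
\[
\E S^2=\sum_{T,T'}\pi(T)\pi(T')s^{-|T\cap T'|}\le\sum_T\pi(T)\sum_{U\subseteq T}s^{-|U|}\Big(\frac s{\s DM}\Big)^{|U|}\le\Big(1+\frac1{\s DM}\Big)^{\s D}\le1+\frac2M .
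\]
Chebyshev's inequality gives $\pr(S<1/2)\le8/M$. If $p=1$, then $S=1$ always, and the second condition is not needed.

Since $\lambda/(48\s DMs^2)=t/4$, the first condition in \eqref{eq:rich} gives $S\le\Phi(A;t/4)\le w(A)/2$. Thus $\pr(w(A)<1)\le8/M$, and
\[
J_{\tau/4}(w)\le\frac1{M-1}+\frac8M\le\frac{10}M .
\]
Theorem~\ref{thm:upper} bounds the risk by $4\sqrt{10/M}\le13/\sqrt M$.

\subsubsection{The conditioning event}

For the second part, put $x=24\s D^5M^3\lambda$ and $t=24\s D^5M\tau$. We condition on the event
\[
\calG=\{\Phi(A;t)\le1\},
\]
and we first show that $\pr(\calG)\ge1-4/M$.

Let $T$ run over the connected subgraphs of $\Gamma$ with $1\le|T|\le\s D$, and put $c_T=x^{|T|/2}n^{-v(T)/2}$. Consider the linear program that maximizes $\sum_Ty_T$ subject to $0\le y_T\le c_T$ and to $\sum_{T\supseteq U}y_T\le(Ms)^{|U|}$ for all nonempty $U\subseteq\Gamma$. Its value is less than $1$, since otherwise a normalized solution would witness richness. By duality there are $\alpha_T,\xi_U\ge0$ with
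\[
\sum_T\alpha_Tc_T+\sum_{U\ne\emptyset}\xi_U(Ms)^{|U|}<1,\qquad
\alpha_T+\sum_{\emptyset\ne U\subseteq T}\xi_U\ge1\quad\text{for all }T .
\]
The variable $\sum_{\emptyset\neq U\subseteq A}\xi_U$ has mean at most $1/M$, so it is at most $1/2$ with probability at least $1-2/M$. In that case $\alpha_T\ge1/2$ for every $T\subseteq A$, and hence
\[
\Phi(A;t)\le2\sum_{T\subseteq A}\alpha_T\,t^{|T|/2}n^{-v(T)/2}.
\]
Since $s^2t=x/M^2$, the right-hand side has mean at most $2/M$. Markov's inequality proves the claim.

\subsubsection{The conditional norm}

Given $\calG$, the law of $A$ is a mixture of uniformly random copies of graphs $A_0$ with $\Phi(A_0;t)\le1$. By convexity, it is enough to prove the remaining estimates for one such $A_0$. Let $\mu(T)$ be the probability that a random copy of $A_0$ contains $T$.

Let $H$ have $z$ edges, where $1\le z\le\s D$. Applying $\Phi(A_0;t)\le1$ to each component of $H$ gives $\cop(H,A_0)^2\le n^{v(H)}t^{-z}$. As $v(H)\le2z$, we have
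\[
\cop(H,\s K_n)\ge\binom n{v(H)}\ge n^{v(H)}(2z)^{-2z}.
\]
There are at most $\binom{z(2z-1)}{z}\le(6z)^z$ isomorphism types with $z$ edges. Put $\theta=1/(\s D^2M)$. Then
\begin{equation}\label{eq:key}
\sum_{|T|=z}\mu(T)^2=\sum_{H:\,|H|=z}\frac{\cop(H,A_0)^2}{\cop(H,\s K_n)}\le\Big(\frac{24\s D^3}t\Big)^z=\Big(\frac\theta\tau\Big)^z .
\end{equation}
By \eqref{eq:psi}, it follows that $\|\s L_{\calG}^{\le\s D}\|^2\le\sum_{z\ge0}\theta^z\le M/(M-1)$. Theorem~\ref{thm:lower}(1) now gives
\[
\kappa_{\s D}(\tau)\ge(1-4/M)(1-1/M)\ge1-5/M .
\]

\subsubsection{Sums of squares}

To prove \eqref{eq:sos}, it suffices by Markov's inequality to show that $\E_1[f^2\mid\calG]\le8\|f\|^2$ for every $f=\sum_T\hat f_T\psi_T$ of degree at most $\s D/2$. Again we plant a random copy of $A_0$.

We need a local form of \eqref{eq:key}. For a fixed set $I$ with $|I|=i\le z\le\s D$,
\begin{equation}\label{eq:local}
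\sum_{T\supseteq I,\ |T|=z}\mu(T)^2\le2^z(\theta/\tau)^{z+i}.
\end{equation}
If $i=0$, this follows from \eqref{eq:key}. If $A_0$ contains no copy of $I$, the sum vanishes. Otherwise \eqref{eq:key} gives $1/\cop(I,\s K_n)\le(\theta/\tau)^i$. The sum in \eqref{eq:local} is the same for every copy of $I$ in $\s K_n$, and adding it over these copies counts each $T$ at most $2^z$ times. A second application of \eqref{eq:key} proves \eqref{eq:local}.

Given $A$, the coordinates of $\s G$ are independent, and $\E_1[\psi_{\{e\}}^2\mid A]\le1+\tau\Ind\{e\in A\}$. Expand $\E_1[\psi_T\psi_{T'}\mid A]$ using this bound and \eqref{eq:psi}. Write $U=T\setminus T'$ and $U'=T'\setminus T$, and split $T\cap T'$ as $V\cup I$. We get
\[
\E_1f^2\le\sum_{V,I,U,U'\text{ disjoint}}|\hat f_{V\cup I\cup U}|\,|\hat f_{V\cup I\cup U'}|\;\tau^{|I|+(|U|+|U'|)/2}\,\mu(I\cup U\cup U').
\]
Fix the sizes $i,u,u'$ of $I,U,U'$, and put $z=i+u+u'$. Only $z\le\s D$ contributes. For fixed $I$, each set $I\cup U\cup U'$ arises from at most $2^z$ pairs $(U,U')$. So \eqref{eq:local} gives
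\[
\sum_{U,U'}\tau^{z+i}\mu(I\cup U\cup U')^2\le(4\theta)^z .
\]
Apply the Cauchy--Schwarz inequality over $(U,U')$, and then over $(V,I)$. A set of size at most $\s D$ has at most $\s D^{i+u}$ decompositions as $V\cup I\cup U$ with the given sizes. The terms with sizes $(i,u,u')$ therefore contribute at most
\[
(4\theta)^{z/2}\,\s D^{(i+u)/2}\,\s D^{(i+u')/2}\,\|f\|^2\le(2/\sqrt M)^z\|f\|^2 .
\]
Summing over $i,u,u'\ge0$ gives $\E_1f^2\le(1-2/\sqrt M)^{-3}\|f\|^2\le8\|f\|^2$. \qed

\subsection{Proof of Theorem~\ref{thm:bip}}

In this proof every bipartite graph has a designated right and left side, and copies respect the sides. For such a graph $H$ with $x$ right vertices, $y$ left vertices and $z$ edges, define
\[
E(H)=xa+yb-z\beta,\qquad G(H)=x(2a-1)+y(2b-1)+z\ell .
\]

\subsubsection{The case $\Xi>0$}

It suffices to find a fixed connected $H$ such that
\begin{equation}\label{eq:good}
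G(H)>0,\qquad E(H')>0\ \text{ for every nonempty }H'\subseteq H .
\end{equation}
To see this, put $\s D=|H|$ and let $\pi$ be uniform on the copies of $H$ in $\Gamma$. Each atom of $\pi$ is $n^{-xa-yb+o(1)}$, so $G(H)>0$ gives the first condition in \eqref{eq:rich}. A fixed edge set with $x'$ right and $y'$ left vertices lies in the random copy with probability at most $n^{-x'a-y'b+o(1)}$. This probability is zero unless the set is a copy of a subgraph of $H$. So the inequalities $E(H')>0$ give the second condition, and Theorem~\ref{thm:graph}(1) applies for large $n$.

\emph{The first term of \eqref{eq:Theta} is positive.} Take a single edge. Then $G(H)>0$ and $2E(H)=G(H)+2-\gamma>0$.

\emph{The second or third term is positive.} If the second is positive, then $2(a-\beta)>1-\gamma>0$. If $a<\beta$, the two terms coincide. So in either case there is $d\in\{1,j\}$ with $d\beta\le a$ and $2a-1+d\ell>0$. Let $H$ be the complete bipartite graph with $d$ left vertices and $x$ right vertices. Then $G(H)>0$ for large $x$. In any subgraph $H'$, each right vertex together with its edges contributes at least $a-d\beta\ge0$ to $E(H')$. Hence $E(H')\ge b>0$.

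\emph{The fourth term is positive.} Call this term $h$. If $a<\beta$, then $j=1$ and $h<b-a\le0$. So we have $j\beta\le a<(j+1)\beta$. Put $\delta=(j+1)\beta-a>0$, so that
\[
h=(j+1)b\gamma-b-\delta .
\]
Since $h>0$ and $\gamma<1$, we have $b/\delta>1/j$. If every right vertex of $H$ has degree $j+1$, then
\[
\frac{G(H)}y=\frac xy\big((j+1)\gamma-1-2\delta\big)+2b-1,
\]
and this equals $h/\delta>0$ at $x/y=b/\delta$. We can therefore choose integers $x$ and $y>j+1$ with $1/j<x/y<b/\delta$ for which this expression is positive.

Let the left side of $H$ be $\mathbb Z_y$. For $0\le i<x$, join right vertex $i$ to the window $\lfloor iy/x\rfloor+\{0,\dots,j\}$. Consecutive windows overlap because $y/x<j$. So $H$ is connected and covers $\mathbb Z_y$, and $G(H)>0$.

Let $H'\subseteq H$ have $y'\ge1$ left vertices, and $x_1$ right vertices of degree $j+1$. Right vertices of smaller degree contribute at least $a-j\beta\ge0$, so $E(H')\ge y'b-x_1\delta$. We claim that $x_1\le y'x/y$. This is clear if $y'=y$. Otherwise the left vertices of $H'$ form disjoint maximal arcs. An arc of length $L>j$ contains at most $(L-j)x/y+1\le Lx/y$ windows, and a shorter arc contains none. This proves the claim. Hence $E(H')\ge y'(b-\delta x/y)>0$, which is \eqref{eq:good}.

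\subsubsection{The case $\Xi<0$}

Take $\s D=\lfloor n^\eta\rfloor$ and $M=n^\eta$. Suppose, for a large $n$, that $\Gamma$ is $(\s D,Ms,24\s D^5M^3\lambda)$-rich, with witness $\pi$. We derive a contradiction when $\eta$ is small, so that Theorem~\ref{thm:graph}(2) applies.

There are at most $z^{2z}\le\s D^{2z}$ types of bipartite graphs with $z$ edges. So some connected type $H$, with parameters $(x,y,z)$, has $\pi$-mass at least $(2\s D^2)^{-z}$. There are at most $k_{\s R}^xk_{\s L}^y$ copies of $H$ in $\Gamma$, and each copy of $H$ contains a copy of each $H'\subseteq H$. The two conditions in \eqref{eq:rich} therefore give
\begin{equation}\label{eq:approx}
G(H)\ge-13\eta z,\qquad E(H')\ge-4\eta z\ \text{ for every }H'\subseteq H .
\end{equation}
We show that $G(H)\le-cz+4\eta z/b$, where $c>0$ depends only on $a,b,\beta,\gamma$. For small $\eta$ this contradicts \eqref{eq:approx}.

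Suppose first that $\ell<0$. We have
\[
G(H)=(2a+2b-2+\ell)+(x-1)(2a-1+\ell)+(y-1)(2b-1+\ell)+(z-x-y+1)\,\ell .
\]
The coefficients $1$, $x-1$, $y-1$ and $z-x-y+1$ are nonnegative because $H$ is connected, and they sum to $z$. They multiply four negative constants, so $G(H)\le-cz$.

Now suppose that $\ell\ge0$. Then $2a-1+\ell<0$ forces $b\le a<1/2$. A right vertex of degree $d\le j$, together with its edges, contributes
\[
2a-1+d\ell\le2a-1+j\ell\le\frac dj\,(2a-1+j\ell)
\]
to $G(H)$. Let the other right vertices number $x'$ and carry $z'\ge(j+1)x'$ edges. Applying \eqref{eq:approx} to the subgraph formed by these edges gives $yb\ge z'\beta-x'a-4\eta z$. Since $-1<2b-1<0$, the remaining part of $G(H)$ satisfies
\[
x'(2a-1)+z'\ell+y(2b-1)\le\frac{x'(a-b)+z'(b\gamma-\beta)}b+\frac{4\eta z}b\le\frac{z'h}{(j+1)b}+\frac{4\eta z}b ,
\]
where $h<0$ is the fourth term of \eqref{eq:Theta}. Adding the two contributions gives
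\[
G(H)\le\frac{z-z'}j\,(2a-1+j\ell)+\frac{z'h}{(j+1)b}+\frac{4\eta z}b\le-cz+\frac{4\eta z}b . \tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm:gauss}}

In Section~\ref{sec:lower}, the derivations of \eqref{eq:kkt}, \eqref{eq:id} and \eqref{eq:sep} use only that $\calV$ is finite-dimensional and that $\bar f$ is a conditional mean given a latent variable. They apply unchanged with $X$ in place of $A$.

For the upper bound, let $Y'=\frac12Y+\frac{\sqrt3}2Z'$, where $Z'$ is an independent standard Gaussian vector. This kernel preserves the null law, and the associated Ornstein--Uhlenbeck operator $\s U_{1/2}$ does not increase degrees. Under the alternative, given $X$, the vectors $Y-X$ and $Y'-X/2$ are standard Gaussian with correlation $1/2$.

Borell's inequality \cite{Bor} states that $\|\s U_\rho h\|_{r'}\ge\|h\|_r$ for $h\ge0$, $r'\le r<1$ and $0\le\rho\le\sqrt{(1-r)/(1-r')}$. Here $\|h\|_r=(\E h(Z)^r)^{1/r}$. Take $r=1/2$, $r'=-1$, $\rho=1/2$ and $h(z)=f(X/2+z)^2$. This gives \eqref{eq:rh} conditionally on $X$. Now apply Lemma~\ref{lem:test} to the minimizer $f$ in the definition of $\kappa_{\s D}[X/2]$.

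Finally, suppose that $X$ is uniform on an orbit, and put $Q=\|\s L_{X/2}^{\le\s D}\|^2$. The polynomial $\s L_{X/2}^{\le\s D}$ is invariant under the group. So $\E[\s L_{X/2}^{\le\s D}(X/2+Z)\mid X]$ is constant on the orbit, and equals its mean $Q$. The choice $f=(\s L_{X/2}^{\le\s D}-1)/Q$ shows that $\kappa_{\s D}[X/2]\le(Q-1)/Q^2+1/Q^2=1/Q$. \qed

\section{Conclusion}

For planted subgraphs at all densities, and for Gaussian additive models, the conditional low-degree method misses no hard region by more than a factor of four in the signal-to-noise ratio. Wherever it fails to give a lower bound, a test of the corresponding complexity succeeds after that increase. At the polynomial scale, the threshold of an arbitrary graph is determined by its small connected subgraphs and by how widely they are spread.

Several questions remain. We do not know the smallest constant that can replace four. The lower bound \eqref{eq:sos} against sums of squares loses a factor polynomial in $\s D$, and it would be interesting to remove this loss. Our test takes time $n^{O(\s D)}$, and one would like to know for which graphs a threshold reached at logarithmic degree can be reached in polynomial time. Finally, a converse of the same kind for the recovery problem would be valuable.

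\end{document}
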